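# Knizhnik–Zamolodchikov equations for Sine_β: the complete Haldane expansion and Dyson's constant for every β

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the joint law of the Prüfer phases of the circular β-ensemble satisfies exact Knizhnik–Zamolodchikov equations. We use them to solve two problems about the Sine_β process, for every β>0. First, we obtain the complete large-distance expansion of every correlation function, with all harmonics and explicit amplitudes. This proves the Forrester–Haldane conjecture and its multi-point extension. Second, we determine the multiplicative constant in the probability of a large gap.

## 1. Results

Throughout, $b=\beta/2$ and $\kappa=2/\beta$. The process Sine_β has intensity $1/(2\pi)$, and $\rho_m$ is its $m$-point correlation function, which is continuous [AN]. We write $\lambda_{jl}=\lambda_j-\lambda_l$, and likewise for other indexed quantities, including the unit vectors $e_j$.

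### 1.1 Correlation functions

Haldane [H] and Forrester [F1] predicted that $\rho_2(0,\lambda)$ has an expansion in harmonics $\cos(\ell\lambda)\lambda^{-4\ell^2/\beta}$. This is known for $\beta=1$ and for even integers $\beta$ [F2]. Integral formulas for rational $\beta$ appear in [Ha, O].

For general $\beta$, Qu and Valkó [QV] proved decay bounds using the Palm measure found by Valkó and Virág [VV2]. Dumaz and Malvy [DM] proved averaged decay bounds for all $m$. The best previous result is that of Assiotis [A], who found the leading term of $\rho_2-1/(4\pi^2)$. He lists the complete expansion, and pointwise asymptotics for $m\ge3$, as open. The paper [CMNN] mentions an unpublished manuscript, which I have not seen, on further Fourier corrections and three- and four-point terms.

Let $Q=\{p\in\mathbb Z^m:\sum p_j=0\}$ and $d=d(\lambda)=\min_{j\ne l}|\lambda_{jl}|$. Put

$$\Phi_p(\lambda)=e^{ip\cdot\lambda}\prod_{j<l}|\lambda_{jl}|^{2\kappa p_jp_l},\qquad A(\ell)=\prod_{j=1}^{|\ell|}\frac{\Gamma(1+\kappa j)}{\Gamma(1-\kappa(j-1))}\quad(\ell\in\mathbb Z).\tag{1}$$

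**Theorem 1.** For every $\beta>0$, $m\ge2$ and $M>0$, uniformly over all $\lambda\in\mathbb R^m$ with $d\ge1$,

$$(2\pi)^m\rho_m(\lambda)=\sum_{\substack{p\in Q,\ r\ge0\\ \kappa|p|^2+r<M}}\Big(\prod_{j=1}^mA(p_j)\Big)\Phi_p(\lambda)P_r(p;\lambda)+O(d^{-M}).$$

Here $P_r$ is a homogeneous polynomial of degree $r$ in the variables $1/\lambda_{jl}$. It equals the finite sum $\sum_{k\in Q}\chi_r(k)$, where $\chi_0(k)=1_{k=p}$ and the $\chi_r$ are determined by the consistent recursion

$$\begin{aligned}i(k_j-p_j)\chi_{r+1}(k)&=\partial_{\lambda_j}\chi_r(k)+\kappa\sum_{l\ne j}\frac{2(p_jp_l-k_jk_l)\chi_r(k)+k_jk_l\big(\chi_r(k+e_{jl})+\chi_r(k-e_{jl})\big)}{\lambda_{jl}},\\ r\chi_r(p)&=\kappa\sum_{j\ne l}p_jp_l\,\chi_r(p+e_{jl}).\end{aligned}\tag{2}$$

For example, $P_0=1$ and $P_1=2i\kappa\sum_{j<l}(1+\kappa p_jp_l)(p_j-p_l)/\lambda_{jl}$. For $m=2$ the theorem reads

$$4\pi^2\rho_2(0,\lambda)\sim\Big(1-\frac{2\kappa}{\lambda^2}+\frac{12\kappa(1-\kappa)^2}{\lambda^4}+\cdots\Big)+\sum_{\ell\ge1}\frac{2A(\ell)^2}{\lambda^{2\kappa\ell^2}}\Big(\cos\ell\lambda-4\kappa\ell(1-\kappa\ell^2)\frac{\sin\ell\lambda}{\lambda}+\cdots\Big).$$

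If $\beta$ is irrational, every harmonic occurs. If $\beta/2$ is a reduced fraction, the $\ell$-th harmonic occurs exactly when $\ell$ is at most its numerator.

### 1.2 Large gaps

Let $H(\lambda)$ be the probability that Sine_β has no point in $[0,\lambda]$. The study of its asymptotics goes back to Dyson [D]. Valkó and Virág [VV1] proved that

$$H(\lambda)\sim K_\beta\,\lambda^{\gamma}\exp\Big(-\frac{\beta\lambda^2}{64}+\Big(\frac\beta8-\frac14\Big)\lambda\Big),\qquad\gamma=\frac{b+\kappa-3}4,\tag{3}$$

with an unidentified constant $K_\beta$. Its value was known for $\beta=2$ [K, E, DIKZ] and $\beta=1,4$ [E]. For general $\beta$ there was only a conjecture [F3].

Let $\mu(z)=\log\Gamma(1+z)-(z+\frac12)\log z+z-\frac12\log2\pi$, let $\gamma_E$ be Euler's constant, and put

$$\omega_\beta=\frac{\log2\pi}4+b\Big(\frac1{12}-\zeta'(-1)\Big)+\frac{\gamma_E}{12b}+\sum_{j\ge1}\Big(\mu(jb)-\frac1{12jb}\Big).$$

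**Theorem 2.** For every $\beta>0$, (3) holds with relative error $O(\lambda^{-1/2})$ and

$$K_\beta=(\pi\beta)^{-3/2}\;2^{\frac{15}4-\frac{19}{12}\left(\frac\beta2+\frac2\beta\right)}\;e^{3\omega_\beta}.$$

The formula returns the three known values
$$K_1=2^{13/24}e^{\frac32\zeta'(-1)},\qquad K_2=2^{7/12}e^{3\zeta'(-1)},\qquad K_4=2^{-13/12}e^{\frac32\zeta'(-1)}.$$

### 1.3 Method and credit

Both theorems rest on a new finite-$n$ identity, Theorem 3. Its scaling limit is an $\mathfrak{sl}_2$ Knizhnik–Zamolodchikov (KZ) system with a diagonal term, of the type studied in [FMTV]. The two-point case of that limit is the moment equation of [QV, LQVV].

For Theorem 1 we diagonalize the system to all orders. A first-order diagonalization and a uniform Fourier bound were used for $m=2$ in [A]. We find the amplitudes by analytic continuation from small real exponential moments, a device also used in [CMNN].

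For Theorem 2 we connect the microscopic regime to a shrinking arc where Selberg's integral applies, as [DIKZ] did for $\beta=2$. The connection uses a change of measure in the spirit of [VV1].

Constants $C$ and $O(\cdot)$ may depend on $\beta$, $m$ and the orders of expansion. They do not depend on $n$ or on the positions of the points unless this is indicated.

## 2. Prüfer phases

Let $a_1,a_2,\dots$ be independent points of the unit disk, where $a_j$ has density $\frac{jb}\pi(1-|a|^2)^{jb-1}$. The function
$$g_a(\theta)=\theta+2\operatorname{Im}\log(1+ae^{-i\theta})$$
lifts the Möbius map $u\mapsto(u+a)/(1+\bar au)$ of the circle. Define

$$\varphi_1(x)=x,\qquad\varphi_{n+1}(x)=x+g_{a_n}(\varphi_n(x)),$$
$$\psi_n(x)=\varphi_n(x)-nx,\qquad\alpha_n(x)=\varphi_n(x)-\varphi_n(0).$$

Note that $|\psi_n|\le\pi n$. Let $U$ be an independent uniform angle. We quote three facts.

**(I)** [KN] The $n$ solutions $x_l$ modulo $2\pi$ of $\varphi_n(x)+U\in2\pi\mathbb Z$ form the circular β-ensemble. Moreover
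$$\cot\frac{\varphi_n(x)+U}2=\sum_lw_l\cot\frac{x-x_l}2,$$
where $(w_l)$ is Dirichlet$(b,\dots,b)$ and independent of the points. This is the Killip–Nenciu theorem, because $e^{i(\varphi_n(x)+U-x)}$ is the Schur function with parameters $a_{n-1}e^{iU},\dots,a_1e^{iU},e^{iU}$.

**(II)** [KS] The process $\alpha_n(\lambda/n)$ converges in finite-dimensional distributions to an increasing process $\alpha(\lambda)$. This process has a continuous version, and $\{\lambda:\alpha(\lambda)+U\in2\pi\mathbb Z\}$ is Sine_β.

**(III)** [LQVV, Proposition 3] If $I$ is a product of $m$ disjoint bounded intervals, then
$$\int_I\rho_m=\frac1{2\pi}\lim_{\eta\downarrow0}\int_I(2\eta)^{1-m}\,\mathbb P\big(\operatorname{dist}(\alpha(\lambda_j)-\alpha(\lambda_1),2\pi\mathbb Z)<\eta\text{ for all }j\big)\,d\lambda.$$
This comes from a change of variables and [VV2, Proposition 3]: the weights $1/\alpha'$ at the points are i.i.d., have mean one, and are independent of the points.

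We also need four elementary observations.

First, $\psi_n$ is a stationary process on the circle, because $g_{ae^{it}}(\theta+t)=g_a(\theta)+t$.

Second, $\int_0^{2\pi}\psi_n=0$. Indeed $\psi_{n+1}-\psi_n=-2\operatorname{Im}\log(1+\bar a_ne^{i\varphi_n})$, and $e^{i\varphi_n}$ is a Blaschke product in $e^{ix}$ that vanishes at the origin.

Third, for fixed $x$ the increments of $\psi_n(x)$ are independent. Expanding $(1+a_j)^p(1+\bar a_j)^{-p}$ and using Gauss's hypergeometric sum gives
$$\mathbb Ee^{ip\psi_n(x)}=\prod_{j=1}^{n-1}\frac{\Gamma(1+jb)^2}{\Gamma(1+jb+p)\Gamma(1+jb-p)},\qquad p\in\mathbb C.$$
The $j$-th factor is $1-\kappa p^2/j+O(j^{-2})$, locally uniformly in $p$. Hence
$$A(p)=\lim_{n\to\infty}n^{\kappa p^2}\,\mathbb Ee^{ip\psi_n(0)}\tag{4}$$
is an even entire function. For a positive integer $p$, the $j$-th factor is $\prod_{l=1}^p\frac{j-\kappa(l-1)}{j+\kappa l}$, so (4) agrees with (1).

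Fourth, for $x>0$ and integers $K\ge0$,
$$\mathbb P(\alpha_n(x)\ge2\pi K)\le(nx/2\pi)^K.\tag{5}$$
To see this, note that $\alpha_j(x)-jx$ is a martingale, and that $\alpha_{j+1}(x)-x$ lies in the same interval $[2\pi l,2\pi(l+1))$ as $\alpha_j(x)$. So the sequence first passes $2\pi l$ with overshoot at most $x$, and never returns below it. By Markov's inequality, it then reaches $2\pi(l+1)$ by time $n$ with conditional probability at most $nx/2\pi$.

## 3. The KZ equations

Put
$$\sigma(x,\theta)=\cot\tfrac x2\,(1-\cos\theta)-\sin\theta=\frac{\cos\frac x2-\cos(\theta-\frac x2)}{\sin\frac x2}.$$

**Theorem 3.** Let $F\in C^\infty(\mathbb R^m)$, with partial derivatives $F_j,F_{jl}$. Let $x_1,\dots,x_m$ be distinct modulo $2\pi$, and put $\theta_j=\varphi_n(x_j)$. Then
$$\partial_{x_j}\mathbb EF(\theta)=\mathbb E\Big[nF_j(\theta)-\kappa\sum_{l\ne j}\sigma(x_{jl},\theta_{jl})F_{jl}(\theta)\Big].\tag{6}$$

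*Proof.* The case $n=1$ holds because $\sigma(x,x)=0$. Assume (6) for $n$. Write $a=a_n$, $g_l=g_a(\theta_l)$ and $g_l'=g_a'(\theta_l)$, and evaluate the derivatives of $F$ at $x+g$. Conditioning on $a$ and using the induction hypothesis gives
$$\partial_{x_j}\mathbb EF(x+g)=\mathbb E\Big[(1+ng_j')F_j-\kappa\sum_{l\ne j}\sigma(x_{jl},\theta_{jl})g_j'g_l'F_{jl}\Big].$$

Möbius maps satisfy $(1-\cos\theta_{jl})g_j'g_l'=1-\cos g_{jl}$. In particular $|\sin\theta_{jl}|\,g_j'g_l'\le g_j'+g_l'$. Since $\mathbb Eg_l'=1$, Fubini's theorem justifies the averaging over $a$ in the integrated form of this identity.

Also $\sigma(x,x+g)=\cot\frac x2(1-\cos g)+\sin g$. So (6) for $n+1$ follows once we show that, for fixed $\theta$,
$$\mathbb E_a\Big[nb(g_j'-1)F_j+\sum_l\big(g_j'g_l'\sin\theta_{jl}+\sin g_{jl}\big)F_{jl}\Big]=0.\tag{7}$$

By rotation invariance we may take $\theta_j=0$. For real $t$ and $u=e^{it}$ we have
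$$g_a'(t)=\frac{1-|a|^2}{|u+a|^2}=1-2\operatorname{Re}\frac a{u+a},\qquad-g_a'(t)\sin t=\operatorname{Im}\frac{1-|a|^2}{u+a}+g_a'(t)\operatorname{Im}a,$$
$$\sin(g_a(0)-g_a(t))=g_a'(0)\Big(\operatorname{Im}\frac{(1+a)^2}{u+a}-\operatorname{Im}a\Big).$$
Together these give
$$-g_a'(0)g_a'(t)\sin t+\sin(g_a(0)-g_a(t))=2\operatorname{Im}\frac{X(a)}{u+a},\qquad X(a)=\frac{1-|a|^2}{1+\bar a}.$$
The right side is the derivative of $a\mapsto g_a(t)$ along the planar vector field $X$. For $\varpi=(1-|a|^2)^{nb-1}$ we have
$$\operatorname{div}(\varpi X)=2\operatorname{Re}\partial_a(\varpi X)=nb\,(g_a'(0)-1)\,\varpi.$$
Thus the bracket in (7) equals $\operatorname{div}(\varpi F_jX)/\varpi$. The flux through $|a|=r$ is $O((1-r)^{nb}|\log(1-r)|)$, which tends to zero as $r\uparrow1$. This proves (7). ∎

## 4. Exponential moments

The following is a Fisher–Hartwig estimate for the phases. Related estimates for characteristic polynomials are proved in [CMNN] using multiplicative chaos. We derive it directly from (6).

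**Proposition 4.** Let $m\ge2$, $d\ge1$ and $s\in[-\frac14,\frac14]^m$. Suppose that the circular distances between $x_1,\dots,x_m$ are at least $\delta=d/n$. Then
$$\mathbb Ee^{\sum s_j\psi_n(x_j)}=e^{O(d^{-1/3})}\prod_j\mathbb Ee^{s_j\psi_n(0)}\prod_{j<l}|e^{ix_j}-e^{ix_l}|^{-2\kappa s_js_l}.$$

*Proof.* Let $\langle\cdot\rangle$ denote expectation under the probability measure tilted by $e^{\sum s_l\psi_n(x_l)}$. Let $\langle\cdot\rangle_j$ correspond to the tilt $e^{s_j\psi_n(x_j)}$.

For a given $j$, write $y=x_j+t$ and $\theta=\varphi_n(y)-\varphi_n(x_j)$. Put
$$f_r(t)=\langle e^{ir\theta}\rangle,\qquad f_r^\circ(t)=\langle e^{ir\theta}\rangle_j,\qquad\Delta_r=f_r-f_r^\circ.$$
Theorem 3 at the points $y,x_1,\dots,x_m$ gives, for $r\ge1$,
$$f_r'=inrf_r+\kappa r(r+is_j)\frac{e^{-it/2}f_{r+1}+e^{it/2}f_{r-1}-2\cos\frac t2\,f_r}{2\sin\frac t2}+O\Big(\sum_{l\ne j}\frac r{\operatorname{dist}(y,x_l)}\Big).\tag{8}$$
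The same equation holds for $f_r^\circ$ without the error term.

The functions
$$h(y)=\langle\psi_n(y)\rangle-\sum_j\langle\psi_n(y)\rangle_j,\qquad h_j(t)=\langle\psi_n(x_j+t)\rangle_j+2\kappa s_j\log|1-e^{it}|$$
have mean zero on the circle. Theorem 3 also gives
$$h'=\kappa\sum_js_j\operatorname{Re}\big[(\cot\tfrac t2-i)\Delta_1\big],\qquad h_j'=\kappa s_j\operatorname{Re}\big[(\cot\tfrac t2-i)f_1^\circ\big],\tag{9}$$
where $t$ and $\Delta_1$ in the sum depend on $j$.

*Step 1: $|\Delta_1(t)|\le C\sqrt{|t|/\delta}$ for $|t|\le\delta/2$.* Take $t>0$; the other case is symmetric. We have $|\Delta_r(t)|\le\min(2,C_nrt)$. So for each $\eta>0$ the quotient
$$\frac{|\Delta_r(t)|}{\sqrt r\,(\eta+\sqrt t)},\qquad r\ge1,\quad0<t\le\delta/2,$$
attains its maximum, which we may assume is positive. At a maximizing pair $(r,t)$ we have $\partial_t|\Delta_r|\ge0$. Since $\Delta_0=0$, we also have
$$|\Delta_{r+1}|+|\Delta_{r-1}|\le\Big(\sqrt{1+\tfrac1r}+\sqrt{1-\tfrac1r}\Big)|\Delta_r|\le\Big(2-\frac1{4r^2}\Big)|\Delta_r|.$$
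Using $r|r+is_j|\le r^2+s_j^2/2$ in (8), we obtain
$$0\le\frac{\kappa|\Delta_r|}{2\sin\frac t2}\Big(-\frac14+s_j^2+\frac{r^2t^2}4\Big)+\frac{Cr}\delta.$$
If $rt\le\frac12$, the parenthesis is at most $-\frac18$, so $|\Delta_r|\le Crt/\delta$. If $rt>\frac12$, the same bound follows from $|\Delta_r|\le2$ and $\delta\le\pi$. In both cases $|\Delta_r|^2\le2|\Delta_r|\le Crt/\delta$. So the maximum is at most $C\delta^{-1/2}$, and we let $\eta\to0$.

*Step 2: integration.* By (8), both $f_1$ and $f_1^\circ$ satisfy $f'=inf+O(\sum_l\operatorname{dist}(y,x_l)^{-1})$. Integration by parts shows that $\int(\cot\frac t2-i)f\,dt=O(1/(n\varrho))$ over any arc at distance at least $\varrho$ from all the $x_l$.

Take $\varrho=d^{1/3}/(2n)\le\delta/2$. By Step 1, the $\varrho$-neighborhoods of the $x_l$ contribute $O(\sqrt{\varrho/\delta})$ to $\int|h'|$. Hence $h$ has oscillation $O(d^{-1/3})$. Since its mean is zero, $h=O(d^{-1/3})$.

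For $h_j$ only the singularity at $x_j$ is present. Integrate by parts for $|t|\ge1/n$, and use $|h_j'|\le C/|t|$ for $|t|<1/n$. This gives $|h_j(t)-h_j(\pi)|\le C(n|t|)^{-1/2}$ for $0<|t|\le\pi$. Since the mean is zero, $|h_j(t)|\le C(n|t|)^{-1/2}$.

Consequently
$$\partial_{s_j}\log\mathbb Ee^{\sum s_l\psi_n(x_l)}=\langle\psi_n(x_j)\rangle=\langle\psi_n(x_j)\rangle_j-2\kappa\sum_{l\ne j}s_l\log|e^{ix_j}-e^{ix_l}|+O(d^{-1/3}).$$
Integrating along the segment from $0$ to $s$ finishes the proof. ∎

Now let $\mathcal K=\{k\in\mathbb C^m:\sum k_j=0,\ |\operatorname{Im}k_j|<\frac14\}$. For $k\in\mathcal K$ and $d(\lambda)\ge1$, put
$$q_k(\lambda)=\mathbb Ee^{i\sum k_j\alpha(\lambda_j)},\qquad\mathbf A(k)=\prod_jA(k_j),$$
and define $\Phi_k$ by (1).

Apply Proposition 4 with $x_j=\lambda_j/n$ and $\sum s_j=0$. By (4), the powers of $n$ cancel. This gives the uniform integrability needed to pass to the limit in (II) for all $k\in\mathcal K$. Thus $q_k$ is holomorphic in $k$, and
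$$q_k(\lambda)=\mathbf A(k)\Phi_k(\lambda)\,e^{O(d^{-1/3})}\qquad\text{for purely imaginary }k\in\mathcal K.\tag{10}$$
Passing to the limit in the integrated form of (6) gives
$$\partial_{\lambda_j}q_k=ik_jq_k+\kappa\sum_{l\ne j}\frac{k_jk_l}{\lambda_{jl}}\big(2q_k-q_{k+e_{jl}}-q_{k-e_{jl}}\big).\tag{11}$$

## 5. Uniform smoothness of the phase law

**Proposition 5.** For every $B>0$, we have $|q_k(\lambda)|\le C_B(1+|k|)^{-B}$ for all $k\in Q$ and $d(\lambda)\ge1$. Moreover,
$$(2\pi)^m\rho_m(\lambda)=\sum_{k\in Q}q_k(\lambda).\tag{12}$$

*Proof.* Let $\Theta_j=\alpha(\lambda_j)+U$ and $Y_j=\cot(\Theta_j/2)$. We first show that $\mathbb Ee^{i\xi\cdot Y}$ decays faster than any power of $|\xi|$, uniformly in $\lambda$.

Write the weights in (I) as independent gamma variables of shape $b$ and mean one, divided by their sum. By (II) and the law of large numbers,
$$|\mathbb Ee^{i\xi\cdot Y}|\le\limsup_n\mathbb E\prod_{l=1}^n\big(1+\kappa^2R_n(nx_l)^2\big)^{-b/2},\qquad R_n(y)=\frac1n\sum_j\xi_j\cot\frac{\lambda_j-y}{2n}.$$
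Put $R(y)=2\sum_j\xi_j/(\lambda_j-y)$. Then $R_n-R\to0$ uniformly on compact sets.

Assume that $|\xi_1|=\max_j|\xi_j|$. The numerator of $R$ has at most $m-1$ complex zeros $z$, and
$$R(y)=\frac{2\xi_1}{\lambda_1-y}\prod_{j\ne1}\frac{\lambda_j-\lambda_1}{\lambda_j-y}\prod_z\frac{y-z}{\lambda_1-z}.$$
Let $L=|\xi|^{1/(6m)}\ge1$. Call $y$ good if $|y-\lambda_1|\le L$ and $|y-z|\ge1/L$ for every $z$. For good $y$,
$$|R(y)|\ge2|\xi_1|L^{-1}\big((1+L)(1+L^2)\big)^{1-m}\ge|\xi|^{1/2}/C.$$

Fix an integer $K$ and let $n$ be large. Proposition 4 gives $\mathbb Ee^{-\alpha_n(L/n)/4}\le Ce^{-L/4}L^{\kappa/8}$. So, outside an event of probability $O_K(L^{-K})$, the window $|y-\lambda_1|\le L$ contains at least $mK$ of the points $nx_l$. By (5), outside another such event, each excluded interval contains at most $K$ points. Then at least $K$ points are good. Therefore
$$|\mathbb Ee^{i\xi\cdot Y}|\le C_K\big(L^{-K}+|\xi|^{-bK/2}\big).$$

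It follows that $Y$ has a smooth density, with each derivative bounded uniformly in $\lambda$. The same then holds for $\Theta$ modulo $2\pi$ in the region where every coordinate is at distance at least $\pi/(2m)$ from $0$.

The law of $\Theta$ is invariant under common rotations, and every point of the torus can be rotated into the interior of that region. So the density of $\Theta$ is uniformly smooth on the whole torus. Its Fourier coefficients are $q_k$ for $k\in Q$ and zero otherwise, which proves the bound.

By (III) and continuity, $\rho_m(\lambda)$ is the value of this density at $0$. This is (12). ∎

## 6. Proof of Theorem 1

### 6.1 Formal diagonalization

Let $\mathcal A_r$ be the space of difference operators
$$(Xf)(k)=\sum_{v\in Q}c_v(k,\lambda)f(k+v)$$
with finitely many terms, where each $c_v$ is a polynomial in $k$ and a homogeneous polynomial of degree $r$ in the $1/\lambda_{jl}$. Write $\operatorname{diag}X=c_0$. The commutator $[k_j,X]$ is obtained by multiplying $c_v$ by $-v_j$.

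Let $T_{jl}$ be the shift by $e_{jl}$, and set
$$D_j=2\kappa\sum_{l\ne j}\frac{k_jk_l}{\lambda_{jl}},\qquad W_j=-\kappa\sum_{l\ne j}\frac{k_jk_l}{\lambda_{jl}}(T_{jl}+T_{lj}),\qquad V_j=D_j+W_j,$$
$$\nabla_j=\partial_{\lambda_j}-ik_j-V_j,\qquad\nabla_j^0=\partial_{\lambda_j}-ik_j-D_j.$$
Then $\nabla_jq=0$ by (11), and $\nabla_j^0\Phi=0$. Both $\sum\lambda_jD_j=-\kappa\sum k_j^2$ and $W:=\sum\lambda_jW_j=-\kappa\sum_{j\ne l}k_jk_lT_{jl}$ lie in $\mathcal A_0$.

The $\nabla_j^0$ commute. So do the $\nabla_j$, as we now check. Directly from the formulas, $\partial_{\lambda_l}V_j$ and $[k_l,W_j]$ are symmetric in $j,l$. It remains to see that $[V_j,V_l]=0$.

On the functions $e^{ik\cdot\theta}$, the operator $V_j$ acts as $-2\kappa\sum_{l\ne j}\Omega_{jl}/\lambda_{jl}$, where
$$\Omega_{jl}=(1-\cos\theta_{jl})\partial_{\theta_j}\partial_{\theta_l}.$$
This is the Casimir tensor of the Lie algebra spanned by $\partial_\theta$, $\cos\theta\,\partial_\theta$ and $\sin\theta\,\partial_\theta$. It commutes with their diagonal action, so $[\Omega_{jl},\Omega_{jh}+\Omega_{lh}]=0$ for distinct $j,l,h$. These relations give $[V_j,V_l]=0$, as for every KZ system.

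**Lemma 6.** There are $G_r\in\mathcal A_r$, with $G_0=1$, such that the formal series $G=\sum G_r$ satisfies $\nabla_jG=G\nabla_j^0$ for all $j$. The functions $\chi_r=G_r1_{\{p\}}$ satisfy (2).

*Proof.* Define
$$\delta_jX=\nabla_jX-X\nabla_j^0=L_jX-i[k_j,X],\qquad L_jX=\partial_{\lambda_j}X-V_jX+XD_j.$$
The maps $\delta_j$ commute, and $L_j$ raises the degree by one. We must solve $i[k_j,G_{r+1}]=L_jG_r$.

Suppose that $G_0,\dots,G_r$ have been found and that each $R_j=L_jG_r$ has zero diagonal. This holds for $r=0$, where $R_j=-W_j$. Since $R_j=\delta_j(G_0+\dots+G_r)$, the expression $\delta_lR_j$ is symmetric in $j,l$. Separating degrees, both $[k_l,R_j]$ and $L_lR_j$ are symmetric. The first symmetry gives a unique $X\in\mathcal A_{r+1}$ with zero diagonal and $i[k_j,X]=R_j$ for all $j$.

The operators $R_j'=L_jX=\delta_j(G_0+\dots+G_r+X)$ have the same two symmetries. In particular their off-diagonal parts equal $i[k_j,X']$ for a single $X'$. Since $\operatorname{diag}[k_j,W_lX']=0$,
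$$\operatorname{diag}L_lR_j'=\partial_{\lambda_l}\operatorname{diag}R_j'+i\operatorname{diag}([k_j,W_l]X').$$
Hence $\partial_{\lambda_l}\operatorname{diag}R_j'$ is symmetric in $j,l$. By Euler's identity for homogeneous functions, the diagonal operator
$$Z=\frac1{r+1}\sum_j\lambda_j\operatorname{diag}R_j'=-\frac{\operatorname{diag}(WX)}{r+1}\in\mathcal A_{r+1}$$
satisfies $\partial_{\lambda_j}Z=-\operatorname{diag}R_j'$. So $G_{r+1}=X+Z$ solves the required equation and has $\operatorname{diag}L_jG_{r+1}=0$. This completes the induction.

The two lines of (2) are the identities $i[k_j,G_{r+1}]=L_jG_r$ and $r\operatorname{diag}G_r=-\operatorname{diag}(WG_r)$. ∎

### 6.2 Asymptotic integration

Fix an integer $N\ge2M+1$. Let $G^{(N)}$ and $F^{(N)}$ be the truncations at degree $N$ of $G$ and of its formal inverse $F=\sum F_r$. Put $y=F^{(N)}q$. Since $\nabla_j^0F=F\nabla_j$,
$$\nabla_j^0y=(\partial_{\lambda_j}F_N-D_jF_N+F_NV_j)\,q.$$
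Multiply by $\lambda_j$ and sum over $j$. We obtain an operator $S\in\mathcal A_N$ such that
$$t\frac d{dt}\,\frac{y_k(t\lambda)}{\Phi_k(t\lambda)}=\frac{(Sq)_k(t\lambda)}{\Phi_k(t\lambda)}.\tag{13}$$

*The amplitudes.* Fix $\lambda$. For $k\in\mathcal K$ and $v\in Q$, (10) gives
$$|q_{k+v}(t\lambda)|\le q_{i\operatorname{Im}k}(t\lambda)\le C_{k,\lambda}\,t^{\kappa|\operatorname{Re}k|^2}|\Phi_k(t\lambda)|,\qquad t\ge1,$$
with a constant that is locally bounded in $k$. By (13), the ratio $y_k(t\lambda)/\Phi_k(t\lambda)$ converges as $t\to\infty$, locally uniformly on the convex domain $\{k\in\mathcal K:\kappa|\operatorname{Re}k|^2<N\}$.

The limit is holomorphic. For purely imaginary $k$ we have $y_k(t\lambda)=q_k(t\lambda)(1+O(1/t))$, so the limit is $\mathbf A(k)$ by (10). By the identity theorem, it is $\mathbf A(k)$ throughout the domain.

*Uniform errors.* Now take $k\in Q$. Then $|q_k|\le1$ and $|\Phi_k(t\lambda)|=t^{-\kappa|k|^2}|\Phi_k(\lambda)|$. If $\kappa|k|^2\le N-1$, integrating (13) over $[1,\infty)$ gives
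$$|y_k(\lambda)-\mathbf A(k)\Phi_k(\lambda)|\le C\int_1^\infty t^{\kappa|k|^2}(td)^{-N}\frac{dt}t\le Cd^{-N}.$$
If $\kappa|k|^2>N-1$, integrating over $[1/d,1]$ gives
$$|y_k(\lambda)|\le C(1+|k|)^C\Big(d^{-\kappa|k|^2}+\int_{1/d}^1t^{\kappa|k|^2}(td)^{-N}\frac{dt}t\Big)\le C(1+|k|)^Cd^{1-N}.$$
The operator $G^{(N)}F^{(N)}-1$ has only terms of degree greater than $N$. Therefore
$$q_k=\sum_{\kappa|p|^2\le N-1}\mathbf A(p)\Phi_p\sum_{r\le N}(G_r1_{\{p\}})(k)+O\big((1+|k|)^Cd^{1-N}\big).$$

The main term vanishes outside a fixed finite set of $k$. Outside that set, take the geometric mean of this bound and the bound of Proposition 5. The sum of $|q_k|$ over those $k$ is then $O(d^{(1-N)/2})=O(d^{-M})$. By (12),
$$(2\pi)^m\rho_m=\sum_{\kappa|p|^2\le N-1}\ \sum_{r\le N}\mathbf A(p)\Phi_pP_r+O(d^{-M}).$$

Finally, spread the charge $p_j$ uniformly on the circle of radius $d/2$ about $\lambda_j$ in $\mathbb C$. The total charge is zero, so the logarithmic energy is nonnegative:
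$$-2\sum_{j<l}p_jp_l\log|\lambda_{jl}|-|p|^2\log(d/2)\ge0.$$
Thus $|\Phi_p|\le(2/d)^{\kappa|p|^2}$, and the terms with $\kappa|p|^2+r\ge M$ can be absorbed into the error. Theorem 1 follows. ∎

## 7. Proof of Theorem 2

### 7.1 A parabolic equation

Let $n\ge2$ and $0<x<2\pi$, so that $\alpha_n(x)>x$. For two points, Theorem 3 reads
$$\partial_x\mathbb EF(\alpha_n(x))=\mathbb E\big[nF'(\alpha_n(x))+\kappa\,\sigma(x,\alpha_n(x))F''(\alpha_n(x))\big].\tag{14}$$

By (I), the probability that the circular ensemble has no point in $[0,x]$ is $H_n(x)=\mathbb E(1-\alpha_n(x)/2\pi)_+$. Smooth this test function on $(2\pi-\eta,2\pi)$ and let $\eta\to0$ in (14). Since $\sigma(x,2\pi)=0$, the second-order term disappears, and
$$H_n'(x)=-\frac n{2\pi}T_n(x),\qquad T_n(x)=\mathbb P(\alpha_n(x)<2\pi).\tag{15}$$
This holds at every $x$, because $T_n$ is monotone and $H_n$ is $C^1$.

For $\lambda\ge1$, the variable $\alpha(\lambda)$ has no atoms, by Proposition 5. Hence $T_n(\lambda/n)\to T(\lambda):=\mathbb P(\alpha(\lambda)<2\pi)$, and
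$$H(\lambda)=\frac1{2\pi}\int_\lambda^\infty T(t)\,dt.\tag{16}$$

In the rest of this section $\alpha\in(x,2\pi)$ is a real variable. Change coordinates to
$$\varepsilon=\pi-\frac x2,\qquad y=\alpha-\pi-\frac x2,\qquad\text{so that }|y|<\varepsilon<\pi.$$
Put $N=b(n-\frac12)$ and
$$c=\sin\tfrac\varepsilon2=\cos\tfrac x4,\quad s=\cos\tfrac\varepsilon2=\sin\tfrac x4,\quad v=\frac{\sin(y/2)}c,\quad\Delta=\cos\tfrac y2,\quad\tau=\tan\tfrac y4.$$
Then $\sigma=c(1-v^2)/s>0$, $c\asymp\varepsilon$ and $s\asymp x$.

By (14), the function $u(\varepsilon,y)=\mathbb P(\alpha_n(x)\le\alpha)$ is a weak solution of
$$\mathcal Lu:=\frac b2u_\varepsilon+(\sigma u_y)_y-Nu_y=0.$$
It is smooth on $|y|<\varepsilon$ by interior parabolic regularity. There is no exceptional null set, since $u$ is monotone in $y$ and the law of $\alpha_n(x)$ is weakly continuous in $x$. As $y\downarrow-\varepsilon$, we have $u\to0$ locally uniformly in $\varepsilon$. As $y\uparrow\varepsilon$, we have $u\to T_n(x)$.

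### 7.2 An approximate solution

Let $\gamma_1=\gamma+1=(1+b+\kappa)/4$. Define $w=\exp(NS_0+S_1+f)$, where
$$S_0=\log\frac{\sin\frac{y+\varepsilon}4}{\cos\frac{y-\varepsilon}4},\qquad S_1=(b-1)\log\cos\frac y4-\frac b2\log(1+v),$$
$$f=\Big(\kappa N^2-\frac{2+b}4\Big)\log c+(\kappa-1)N\log\tan\frac\varepsilon4+\gamma_1\log s.$$
We have $v_y=\Delta/(2c)$ and $v_\varepsilon=-sv/(2c)$, and
$$\partial_yS_0=\frac s{2c(1+v)},\qquad\partial_\varepsilon S_0=\frac\Delta{2c(1+v)},\qquad J:=\sigma\partial_yS_1=\frac{(1-b)c(1-v^2)\tau-b\Delta(1-v)}{4s}.$$

Expand $R:=\mathcal Lw/w$ in powers of $N$. The coefficient of $N^2$ is $\frac s{4c}-\frac s{4c}=0$. The coefficient of $N$ is
$$\frac{b\Delta}{4c(1+v)}+\frac{1-b-\Delta}{4c}-v\,\partial_yS_1,$$
which vanishes because $cv\tau=1-\Delta$.

The remaining terms are $\frac b2\partial_\varepsilon S_1+J_y+J^2/\sigma$ and the $N$-independent part of $\frac b2f'$. Using $\Delta^2=s^2+c^2(1-v^2)$, they give
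$$16cs\,R=\Pi(y)-\Pi(0),\tag{17}$$
where
$$\Pi=b^2\big(s^2+c^2(1-v)^2\big)+2b\big(\Delta^2+c^2v(1-v)\big)+(1-b)\Big[c^2(1-v^2)\big(1+(2-b)\tau^2\big)-2c\tau\Delta\big(2v+b(1-v)\big)\Big]$$
and $\Pi(0)=b^2+2b+(1-b)c^2$. Since $|\tau|\le|v|$ and $1-\Delta\le v^2$, we conclude that
$$|R|\le\frac{C|v|}{\varepsilon x}.\tag{18}$$

We will show that the ratio $r=u/(n^{\gamma_1}w)$ is nearly constant once $nx$ is large.

**Lemma 7.** There is $\lambda_0\in(0,1)$, independent of $n$, such that $r\le C$ on the slice $x=\lambda_0/n$.

*Proof.* Put $\bar w=(ns)^{b-1/2}s^{-\gamma_1}w$. Consider the region
$$\mathcal D=\{0<x\le\lambda_0/n,\ x<\alpha<nx\}.$$
There $(c,s,v,\Delta,\tau)=(1,0,-1,0,-1)+O(\lambda_0)$. By (17),
$$16cs\,\frac{\mathcal L\bar w}{\bar w}=(4b^2-4b)-(b^2+b+1)-4b\big(b-\tfrac12-\gamma_1\big)+O(\lambda_0)=-2b+O(\lambda_0).$$
Fix $\lambda_0$ so that this is negative.

We have $e^{S_0}=\sin\frac{\alpha-x}4/\sin\frac\alpha4\ge1-x/\alpha$. For $nx\le1$ we also have $1+v\le\alpha^2$ and $e^fs^{-\gamma_1}\asymp1$. Hence
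$$\bar w\ge C^{-1}(nx)^{b-1/2}\alpha^{-b}(1-x/\alpha)^N\qquad(nx\le1).\tag{19}$$

Now compare $u$ and $\bar w$ on the parabolic boundary of $\mathcal D$.

- On $\alpha=nx$, (19) gives $u\le1\le C\bar w$.
- On $\alpha=x$, the function $u$ vanishes.
- As $x\to0$ with $n$ and $\eta>0$ fixed, $\bar w\to\infty$ uniformly on $(1+\eta)x\le\alpha\le nx$. On $\alpha\le(1+\eta)x$ we have $\limsup u\le\mathbb P(\varphi_n'(0)\le1+\eta)$. This tends to zero with $\eta$, because $\varphi_n'(0)>1$.

The maximum principle gives $u\le C\bar w$ in $\mathcal D$. On the rest of the slice $x=\lambda_0/n$, (19) gives $\bar w\ge1/C$. On the whole slice $\bar w\asymp n^{\gamma_1}w$, so the lemma follows. ∎

### 7.3 The ratio is nearly constant

Write $\varepsilon_L=\pi-L/(2n)$ for the value of $\varepsilon$ at $x=L/n$.

**Lemma 8.** For all large $L$ and all $n\ge n_0(L)$, the oscillation of $r$ on $\{n^{-2}\le\varepsilon\le\varepsilon_{3L},\ |y|<\varepsilon\}$ is at most $C\eta$, where $\eta=L^{-1/2}+n^{-1/2}\log n$. The constant $C$ does not depend on $L$.

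*Proof. Step 1: a Feynman–Kac formula.* The ratio satisfies
$$\frac b2r_\varepsilon+\sigma r_{yy}+(h-Nv)r_y+Rr=0,\qquad h=\sigma_y+2J.$$
Here $\sigma_y=-v\Delta/s$, so $|h|\le C/x$ and $|h_y|\le C/(\varepsilon x)$. Consider the diffusion, with $\varepsilon$ as time,
$$dY=2\kappa(h-Nv)\,d\varepsilon+2\sqrt{\kappa\sigma}\,dB.$$

Near either boundary, the distance $z$ of $Y$ to that boundary has variance rate $4\kappa z+O(z^2)$. Its drift at $z=0$ is at least $2\kappa(N+1)-1>2\kappa$. As for a squared Bessel process of dimension greater than two, $Y$ does not reach the boundary.

We claim that for $\varepsilon'<\varepsilon''<\pi$,
$$r(\varepsilon',y)=\mathbb E_{\varepsilon',y}\Big[r(\varepsilon'',Y_{\varepsilon''})\exp\Big(2\kappa\int_{\varepsilon'}^{\varepsilon''}R\,d\varepsilon\Big)\Big].\tag{20}$$
Since $\mathcal L1=\mathcal Lu=0$, both $\mathcal M=e^{2\kappa\int R}/w$ and $u\mathcal M$ are nonnegative local martingales. Stop them at a small distance from the boundary, and let that distance tend to zero.

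Exits on the left contribute at most the initial value of $\mathcal M$ times the supremum of $u$ there, which tends to zero. Exits on the right have vanishing probability, and $u\mathcal M$ is bounded there. Monotone convergence for the remaining paths proves (20).

*Step 2: the potential is negligible.* Put $\xi=Y/\varepsilon$. Then $v\xi\ge\xi^2$ and $|v|\le\frac\pi2|\xi|$. Itô's formula gives
$$\varepsilon\frac d{d\varepsilon}\mathbb E\xi^2\le-(4n-2)\mathbb E\xi^2+\frac Cx.$$
Since $1/x$ increases with $\varepsilon$, for any starting point at time $\varepsilon'$ we get
$$\mathbb E|\xi_\varepsilon|\le(\varepsilon'/\varepsilon)^{2n-1}+C(nx)^{-1/2}.\tag{21}$$

By (18) and (21), $\mathbb E\int_{\varepsilon'}^{\varepsilon_L}|R|\,d\varepsilon\le C\eta$, uniformly over starting points with $n^{-2}\le\varepsilon'\le\varepsilon_L$. Khasminskii's lemma (expand the exponential and use the Markov property) then gives
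$$\mathbb E\exp\Big(2\kappa\int_{\varepsilon'}^{\varepsilon_L}|R|\,d\varepsilon\Big)\le1+C\eta\tag{22}$$
for $L\ge L_0$ and large $n$, where $L_0$ depends only on $\beta$.

Lemma 7, (18) and (20) show that $r\le C$ for $\lambda_0\le nx\le L_0$. By (22) with $L=L_0$, it follows that $r\le C$ for all $n^{-2}\le\varepsilon\le\varepsilon_{L_0}$. Hence, for $L\ge L_0$,
$$r(\varepsilon',y)=\mathbb E_{\varepsilon',y}\,r(\varepsilon_L,Y_{\varepsilon_L})+O(\eta).\tag{23}$$

*Step 3: coupling.* Start independent copies $Y,Y'$ from any two points of the region in the lemma. On $I=[\varepsilon_{2L},\varepsilon_L]$, (21) gives $\mathbb E|Y|+\mathbb E|Y'|\le CL^{-1/2}$.

Let $Z=|Y-Y'|\le2\pi$, and let $\mathfrak t$ be the first meeting time in $I$, with $\mathfrak t=\infty$ if there is none. Since $v$ is increasing in $y$, the drift of $Z(4\pi-Z)$ before $\mathfrak t$ is at most $CZ/x-4\kappa\sigma(Y)$. Therefore
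$$\mathbb E\int_I\sigma(Y)1_{\varepsilon<\mathfrak t}\,d\varepsilon\le CL^{-1/2}.$$

Now $\sigma=(c/s)(1-v^2)$, $\int_I(c/s)\,d\varepsilon\asymp1$, and $\mathbb Ev^2\le CL^{-1/2}$ on $I$. So $\mathbb P(\mathfrak t=\infty)\le CL^{-1/2}$. The laws of $Y_{\varepsilon_L}$ and $Y'_{\varepsilon_L}$ thus differ by at most $CL^{-1/2}$ in total variation. Together with (23) and $r\le C$, this proves the lemma. ∎

### 7.4 Matching the two ends

We evaluate $r$ at the right boundary $y=\varepsilon$, where $u=T_n(x)$ and
$$w=2^{-b/2}c^N\cos^{b-1}(\varepsilon/4)\,e^f.$$

*The shrinking arc, $\varepsilon=n^{-2}$.* Here $H_n(x)$ is the probability that all $n$ points lie in a given arc of length $2\varepsilon$. Let $D=n+bn(n-1)$. The normalizing constant of the ensemble is $(2\pi)^n\Gamma(1+nb)/\Gamma(1+b)^n$, so
$$H_n(x)=\frac{(2\varepsilon)^D\,\Gamma(1+b)^n}{(2\pi)^n\,\Gamma(1+nb)}\int_{[0,1]^n}\prod_{j<l}|t_{jl}|^\beta\prod_{j<l}\Big(\frac{\sin\varepsilon t_{jl}}{\varepsilon t_{jl}}\Big)^\beta dt.$$
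The logarithm of the last product is $O(n^2\varepsilon^2)$, and so is $\varepsilon\partial_\varepsilon$ of that logarithm. By (15) and Selberg's integral,
$$T_n(x)\sim\frac{2\pi D}n\,\frac{(2\varepsilon)^{D-1}}{(2\pi)^n}X_n,\qquad X_n=\frac{\prod_{j=1}^{n-1}\Gamma(1+jb)^3}{\prod_{j=n-1}^{2n-2}\Gamma(2+jb)}.$$
At the same point,
$$w\sim(\varepsilon/2)^{D-1}\,2^{(b-1)n+\frac12-b}.$$

Let $\Lambda_n=\prod_{j=1}^n\Gamma(1+jb)$ and $\vartheta=(b+\kappa+3)/12$. Stirling's formula and Glaisher's formula for $\sum j\log j$ give
$$\log\Lambda_n=\frac{bn^2}2\Big(\log bn-\frac32\Big)+\frac{(b+1)n}2(\log bn-1)+\frac n2\log2\pi+\vartheta\log n+\omega_\beta+o(1).$$
Moreover,
$$X_n=\frac{\Lambda_n^4}{\Lambda_{2n}}\cdot\frac{\Gamma(1+2bn)\,\Gamma(1+2bn-b)}{\Gamma(1+bn)^4\,\Gamma(1+bn-b)\prod_{j=n-1}^{2n-2}(1+jb)}.$$
The two factors are asymptotic, respectively, to
$$4^{-bn^2}\Big(\frac{bn}{2e}\Big)^{(b+1)n}(2\pi)^nn^{3\vartheta}2^{-\vartheta}e^{3\omega_\beta}\qquad\text{and}\qquad\frac{2^{(4b-2)n+\frac52-b-\kappa}}{(2\pi bn)^{3/2}}\Big(\frac{bn}e\Big)^{-(b+1)n}.$$
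Since $3\vartheta-\frac12=\gamma_1$, all dependence on $n$ cancels in $r$, and
$$r\longrightarrow r_*=(2\pi b)^{-1/2}\,2^{-\kappa-\vartheta}\,e^{3\omega_\beta}.$$

*The microscopic gap, $x=\lambda/n$.* For fixed $\lambda$ we have $T_n(x)\to T(\lambda)$ and
$$n^{\gamma_1}w\longrightarrow2^{\frac12-b}(\lambda/4)^{\gamma_1}\exp\Big(-\frac{b\lambda^2}{32}+\frac{(b-1)\lambda}4\Big).$$

Apply Lemma 8 with $L=\lambda/3$ and let $n\to\infty$. This gives
$$T(\lambda)=\big(r_*+O(\lambda^{-1/2})\big)\,2^{\frac12-b}(\lambda/4)^{\gamma_1}\exp\Big(-\frac{b\lambda^2}{32}+\frac{(b-1)\lambda}4\Big).$$
Integrating in (16) multiplies the main term by $\frac8{\pi b\lambda}(1+O(1/\lambda))$. So (3) holds with relative error $O(\lambda^{-1/2})$ and
$$K_\beta=\frac8{\pi b}\,2^{\frac12-b-2\gamma_1}\,r_*=(\pi\beta)^{-3/2}\,2^{\frac{15}4-\frac{19}{12}(b+\kappa)}\,e^{3\omega_\beta}.$$
This proves Theorem 2. ∎
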